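\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dwp}{d_{\rm WP}}
\newcommand{\dl}{d_{\log}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}

\title[A bi-Lipschitz model for convex core volume]{A bi-Lipschitz model for the volumes of quasi-Fuchsian convex cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

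\begin{abstract}
We show that the volume of the convex core of the quasi-Fuchsian manifold $Q(X,Y)$ is comparable, with no additive error, to the distance from $X$ to $Y$ in an explicit Finsler metric on Teichm\"uller space. The metric is obtained from the Weil-Petersson metric by replacing $L^2$ with $L\log L$. In genus $g$ the distortion has order $\log g$, and no choice of metrics makes it bounded in $g$. We also find the optimal form of Brock's comparison with the Weil-Petersson distance $d$. Up to universal factors, the volume lies between $d^2\log(1+1/d)$ and $\sqrt g\,d$, and both bounds are attained in every genus and at every scale.
\end{abstract}

\maketitle

\section{Introduction}

A quasi-Fuchsian manifold is determined by two Riemann surfaces, and the volume of its convex core measures how different they are. In this paper we ask how nearly that measurement is a distance.

Let $S$ be a closed oriented surface of genus $g\ge2$. For $X,Y\in\Teich(S)$, let $\vol(X,Y)$ be the volume of the convex core of the quasi-Fuchsian manifold $Q(X,Y)$. Brock \cite{Br} proved that
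$$K_1^{-1}\dwp(X,Y)-K_2\le\vol(X,Y)\le K_1\dwp(X,Y)+K_2,$$
with constants depending on $S$. These inequalities say nothing about small volumes, and the lower bound is false without $K_2$.

We remove the additive error by changing the norm. The Weil-Petersson length of a tangent vector at $X$ is the $L^2$ norm of the harmonic Beltrami differential $\mu$ representing it. Let $\fa=4\pi(g-1)$ be the area of $X$, let $|\mu|^*$ be the decreasing rearrangement of $|\mu|$, and consider the $L\log L$ norm
$$\|\mu\|_{\log}=\int_0^{\fa}|\mu|^*(s)\log\frac{\fa}{s}\,ds .$$
Let $\dl$ be the resulting path metric on $\Teich(S)$.

\begin{theorem}\label{thm:model}
There is a universal constant $C$ such that for all $g\ge2$ and all $X,Y\in\Teich(S)$,
$$\frac{\dl(X,Y)}{C\log g}\le\vol(X,Y)\le C\,\dl(X,Y).$$
In every genus, each inequality is attained up to a universal factor.
\end{theorem}

The same methods give the best possible comparison with the Weil-Petersson distance itself.

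\begin{theorem}\label{thm:wp}
There is a universal constant $C$ such that for all $g\ge2$ and all distinct $X,Y\in\Teich(S)$, the distance $d=\dwp(X,Y)$ satisfies
$$\frac1C\,d^2\log\Big(1+\frac1d\Big)\le\vol(X,Y)\le C\sqrt g\;d .$$
For every $g\ge2$ and $t>0$, each inequality is attained up to a universal factor by a pair for which $d$ is within a universal factor of $t$.
\end{theorem}

The lower bound has order $d$ when $d$ is large and order $d^2\log(1/d)$ when $d$ is small.

One would like a version of Theorem~\ref{thm:model} in which the genus does not appear. There is none, even if we allow metrics that are not path metrics.

\begin{theorem}\label{thm:no}
Given $C_0$, for all sufficiently large $g$ there is no metric $D$ on $\Teich(S)$ with $D\le\vol\le C_0D$.
\end{theorem}

Thus the least possible distortion tends to infinity with $g$ and is $O(\log g)$. We do not determine its exact order, and we treat only closed surfaces.

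\head{Outline of the proofs.}
Let $d_1$ be the path metric defined by the $L^1$ norm of harmonic Beltrami differentials.

\smallskip\noindent{\em Bounding volume from below.}
The slope of renormalized volume for $d_1$ is comparable to the sup norm of a Schwarzian derivative. By the Ahlfors-Weill theorem, it is small only near the Fuchsian locus. We show that it is not small at noded surfaces either, and Ekeland's principle then bounds $d_1$ by the volume.

When the volume is small, reflection in the limit set identifies $X$ with $Y$ outside some thin annuli. The thickness of the core decays at most like $e^{-s}$ over a distance $s$, while a collar widens like $e^s$. An exceptional annulus of circumference $r$ therefore forces volume $r\log(1/r)$. It can be replaced at a Weil-Petersson cost of $\sqrt r$.

\smallskip\noindent{\em Bounding volume from above.}
Core volume and renormalized volume differ by about the length of the bending lamination. We bound this length by the integral of a maximal function of the Schwarzian derivative. As with the Hardy-Littlewood maximal function, the integral is controlled by the $L\log L$ norm.

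\smallskip\noindent{\em The dependence on the genus.}
On a surface with a very wide collar, the volume is governed by the roundness of the limit set as seen from one point. A rapidly oscillating motion of the circle costs little in this sense, but it can produce a slow drift. The limit set moves by the Hilbert transform of the drift, which can be much larger.

\head{History and references.}
Schlenker \cite{Sch} used renormalized volume to prove Brock's upper bound with multiplicative constant $O(\sqrt g)$. The additive constant can be taken to be $O(g)$ \cite{BBB1}. Aougab, Taylor and Webb \cite{ATW} gave an effective lower bound, with multiplicative constant decaying exponentially in $g\log g$. Bridgeman, Brock and Bromberg \cite{BBB2} proved $\vol\ge A(S)(\dwp-\delta)$, with $\delta$ universal and $A(S)$ ineffective. The strategy of descending along renormalized volume, and opening nodes when they form, is theirs. For closed fibered manifolds, Rudd \cite{Ru} relates volume to Weil-Petersson translation length through scalar curvature.

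Bending length is compared with norms of the Schwarzian in \cite{BBB1,BB}. Barbot and Fillastre \cite{BF} study an infinitesimal version of core volume and relate it to the earthquake norm. Masai \cite{Ma} shows that renormalized volume fails the triangle inequality and constructs a distance from it. Our function $\theta$ is a version of the $\beta$-numbers that Bishop \cite{Bi} relates to the thickness of convex hulls. The pinching estimate in Lemma~\ref{lem:surgery} follows an idea of Wolpert \cite{W1}. The kernel in Lemma~\ref{lem:bers} is the classical one for the Bers embedding, and $L^2$ estimates for it appear in \cite{TT2}.

\head{Plan of the paper.}
Section~\ref{sec:prelim} collects background, and section~\ref{sec:dist} compares the three distances. We bound the volume from below in section~\ref{sec:lower} and from above in section~\ref{sec:upper}. Section~\ref{sec:sharp} shows that the bounds are attained. We prove Theorem~\ref{thm:no} in section~\ref{sec:genus}.

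\section{Norms, collars and Schwarzian derivatives}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. We write $a\asymp b$ if $a\lesssim b\lesssim a$, so no additive error is allowed. Integrals over a surface use hyperbolic area. We denote by $B(x,k)$ and $\cN_k(E)$ the open $k$-neighborhoods of a point and of a set.

\head{Collars.}
Let $\iota(x)$ be the minimum of $1$ and the injectivity radius at $x$. It changes by a bounded factor over a bounded distance, and $\area B(x,k)\asymp\iota(x)$ for each fixed $k\ge1$.

Let $\gamma$ be a simple closed geodesic of length $\ell_\gamma\le1$. The circle at distance $s$ from $\gamma$ in its collar has length $r=\ell_\gamma\cosh s$. For $t\le2$ we put $A_\gamma(t)=\{r\le t\}$ if $t>\ell_\gamma$, and $A_\gamma(t)=\varnothing$ otherwise. By the collar lemma \cite{Bu}, the annuli $A_\gamma(2)$ are embedded and disjoint, and $\iota\asymp r$ on them. For $t\le1$ we have $\iota\gtrsim t$ outside $\bigcup_\gamma A_\gamma(t)$. The area of $A_\gamma(t)$ is at most $2t$. Circles of lengths $r_1<r_2$ on one side of $\gamma$ are at distance at least $\log(r_2/r_1)$, and they bound an annulus of modulus at least $1/r_1-1/r_2$.

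\head{Norms.}
Let $\Phi(m)=m\log(e\fa/m)$ for $m\le\fa$, and $\Phi(m)=\fa$ for $m\ge\fa$. This function is concave and nondecreasing, and
$$\|u\|_{\log}=\int_0^\infty\Phi(\area\{|u|>t\})\,dt .$$
We have
\begin{equation}\label{eq:norms}
\|u\|_1\le\|u\|_{\log}\le\sqrt{2\fa}\,\|u\|_2,\qquad
\|u\|_{\log}\le b\,\Phi(\|u\|_1/b)\ \text{ if }|u|\le b .
\end{equation}
The symbol $*$ stands for any of $1$, $2$, $\log$, so that $d_2=\dwp$. A positive operator that increases neither $\|\cdot\|_1$ nor $\|\cdot\|_\infty$ does not increase $\int_0^s|u|^*$ for any $s$. Hence it does not increase $\|\cdot\|_*$ \cite{BS}.

One such operator is $\cA$, where $\cA u(x)$ is the Euclidean mean of $u$ over the unit disk $\D$ in a uniformization centered at $x$. The harmonic representative of a Beltrami differential $\mu$ has modulus at most $3\cA|\mu|$. So any representative may be used to bound the length of a path, at the cost of a factor $3$.

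Put $u^\#(x)=\sup_{B(x,1)}|u|$. For a holomorphic quadratic differential $\phi$, we write $|\phi|$ for its pointwise hyperbolic norm. If $u=|\phi|$, or if $u$ is the modulus of a harmonic Beltrami differential, the mean value inequality gives
\begin{equation}\label{eq:mean}
u^\#(x)\lesssim\frac1{\iota(x)}\int_{B(x,2)}u,\qquad u^\#\lesssim\cA u,\qquad\|u^\#\|_*\lesssim\|u\|_* .
\end{equation}

\begin{lem}\label{lem:area}
For $E\subset X$ and $k\ge1$ we have $\area\cN_k(E)\lesssim e^k\area\cN_1(E)$. If $f\colon X\to Y$ is $K$-quasiconformal, then $\area f(E)\le C(K)\area\cN_1(E)$, and hence $\|u\circ f^{-1}\|_*\le C(K)\|u^\#\|_*$.
\end{lem}

\begin{proof}
We measure sets of pairs $(x,y)$ in the universal covers, modulo $\pi_1(S)$, in two ways. First take the pairs with $y$ over $\cN_1(E)$ and $d(x,y)<k+1$. Each $y$ is paired with a set of area $O(e^k)$, and each $x$ over $\cN_k(E)$ is paired with at least a unit disk.

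Next take the pairs with $y$ over $\cN_1(E)$ and $d(x,f(y))<1$. Each $y$ is paired with a unit disk. Each $x$ over $f(E)$ is paired with at least a disk of radius $c(K)$, because $K$-quasiconformal homeomorphisms of the hyperbolic plane are uniformly equicontinuous. The last assertion follows by taking $E=\{|u|>t\}$.
\end{proof}

\head{Normalized coordinates.}
Let $\Lambda$ be the limit set of $Q(X,Y)$, and let $\Omega_X,\Omega_Y$ be its complementary disks. Given $x\in\Omega_X$, there is a M\"obius coordinate $\xi$, unique up to rotation, in which the Riemann map $F\colon(\D,0)\to(\Omega_X,x)$ is
$$F(z)=\frac1z+\sum_{n\ge1}b_nz^n .$$
We call $\xi$ the {\em normalized coordinate at $x$}. In it, $\Lambda$ lies in $\{|\xi|\le2\}$ and has diameter at least $1$.

The Schwarzian derivative of $F$ descends to a quadratic differential $\phi_X$ on $X$, with $|\phi_X|(x)=\frac32|b_1|\le\frac32$. We write $\phi_X[Y]$ when the second surface needs to be named. The area theorem gives
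\begin{equation}\label{eq:beta}
\beta_X(x)^2:=\sum n|b_n|^2=1-\frac1\pi\area_\xi(\Omega_Y),
\end{equation}
where $\area_\xi$ is Euclidean area. We use the same notation with $X$ and $Y$ exchanged.

Let $R(x)$ be the point $\xi=0$. This is the {\em Ahlfors-Weill reflection}. It is equivariant, and
$$R(F(z))=F+\frac{(1-|z|^2)F'}{\bar z-(1-|z|^2)F''/2F'}=\bar z+3b_1z+O(|z|^2).$$
So where $|\phi_X|<\frac12$, it is an orientation-reversing local diffeomorphism whose Beltrami coefficient has modulus $2|\phi_X|$. If $\|\phi_X\|_\infty<\frac12$, the theorem of Ahlfors and Weill \cite{AW} says that $R$ is a homeomorphism $\Omega_X\to\Omega_Y$. It then descends to a marking-preserving quasiconformal map $X\to Y$.

\begin{lem}\label{lem:bers}
Suppose $X$ is fixed and $Y$ moves with velocity represented by $\mu$. Then $\|\dot\phi_X\|_*\le\frac32\|\mu\|_*$ and $\|\dot\phi_X\|_\infty\le\frac32\|\mu\|_\infty$. For all $X$ and $Y$,
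$$\|\phi_X\|_*\le\tfrac32\,d_*(X,Y),\qquad\|\beta_X\|_2\le\dwp(X,Y).$$
\end{lem}

\begin{proof}
For a function $u$ on $Y$, let $Pu(x)=\frac1\pi\int_{\Omega_Y}u\,d\!\area_\xi$ in the normalized coordinate at $x$. In an arbitrary affine coordinate, with hyperbolic metric $\rho|dx|^2$ on $\Omega_X$, this reads
$$Pu(x)=\frac4{\pi\rho(x)}\int_{\Omega_Y}\frac{u(y)}{|x-y|^4}\,|dy|^2 .$$
So the adjoint of $P$ is the same operator with $X$ and $Y$ exchanged. By \eqref{eq:beta}, $P$ increases neither the $L^\infty$ nor the $L^1$ norm.

In the normalized coordinate, $\dot F=w\circ F$, where $w(\xi)=\frac1\pi\int\mu(y)(\xi-y)^{-1}|dy|^2$. Thus $|\dot b_1|\le P|\mu|(x)$, which gives the bounds on $\dot\phi_X$. The Beurling transform is an $L^2$ isometry, so
$$\sum n|\dot b_n|^2=\frac1\pi\int_{\Omega_X}|w'|^2\,d\!\area_\xi\le P(|\mu|^2)(x).$$
Now integrate along paths starting at $Y=X$, where all $b_n$ vanish, and use Minkowski's inequality.
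\end{proof}

\head{Renormalized volume.}
We use the following properties of the renormalized volume $V_R(X,Y)$. It is smooth and vanishes when $X=Y$. If $X$ moves with velocity $\mu$, then
\begin{equation}\label{eq:var}
\dot V_R=\kappa\re\int_X\phi_X\,\mu,
\end{equation}
where $\kappa>0$ is a universal normalizing constant \cite{TT1,KS}; see also \cite[Thm.~1.1]{BBB2}. If $L$ is the total length of the bending lamination, then
$$V_R\ge0,\qquad\vol-\tfrac12L\le V_R\le\vol-\tfrac14L$$
by \cite{Sch} and \cite[Cor.~1.3, Thm.~3.7]{BBB1}.

The {\em projective metric} at $x\in\Omega_X$ is the least of the hyperbolic metrics of the round disks in $\Omega_X$ containing $x$. Write its length element as $1+p_X$ times the hyperbolic one. Then $0\le p_X\le1$, and the projective area of $X$ exceeds $\fa$ by the bending length on that side \cite[\S2]{BBB1}. Therefore
\begin{equation}\label{eq:split}
\vol(X,Y)\asymp V_R(X,Y)+\|p_X\|_1+\|p_Y\|_1,\qquad0\le V_R(X,Y)\lesssim d_1(X,Y).
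\end{equation}

\begin{lem}\label{lem:L1}
We have $|\phi_X|\lesssim p_X$, and hence $\|\phi_X\|_1\lesssim\vol(X,Y)$.
\end{lem}

\begin{proof}
Let $T$ be a M\"obius map from $(\D,0)$ to the extremal round disk at $x$. Then $F^{-1}\circ T=\sum c_nz^n$ maps $\D$ into itself, and $|c_1|=1/(1+p_X(x))\ge\frac12$. The coefficients of such a map satisfy $|c_2|,|c_3|\le1-|c_1|^2$. So its Schwarzian at $0$ is $O(p_X(x))$, and by the chain rule the same is true of $F$.
\end{proof}

\section{Comparing distances on Teichm\"uller space}\label{sec:dist}

We first show that a thin annulus can be changed arbitrarily at small cost.

\begin{lem}\label{lem:surgery}
Let $A=\bigcup A_\gamma(r_\gamma)\subset X$ be a possibly empty union of annuli, with $r_\gamma\le1$, and let $s=\sum r_\gamma$. Let $f\colon X\to Y$ be a marking-preserving quasiconformal map such that $u=|\mu_f|1_{X-A}$ is at most $\frac12$. Then
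$$d_1(X,Y)\lesssim\|u^\#\|_1+s,\qquad\dwp(X,Y)\lesssim\|u^\#\|_2+\sqrt s,$$
$$\dl(X,Y)\lesssim\|u^\#\|_{\log}+\Phi(s).$$
\end{lem}

\begin{proof}
Deform $X$ by $t\mu_f1_{X-A}$ for $0\le t\le1$. By Lemma~\ref{lem:area}, this path has $d_*$-length $O(\|u^\#\|_*)$. Its endpoint $X_1$ differs conformally from $Y$ only on $A$.

Each component $A_\gamma(r_\gamma)$ is flanked by the two annuli of $A_\gamma(2r_\gamma)-A_\gamma(r_\gamma)$. In $X_1$ these have modulus at least $1/(6r_\gamma)$. Regard them as flat cylinders and stretch their heights by $e^t$. By the Schwarz lemma, their middle circles then have hyperbolic length $O(e^{-t}r_\gamma)$. An essential annulus in a hyperbolic surface has area at most the length of its boundary. So the annulus between the two middle circles has area $O(e^{-t}r_\gamma)$, whatever conformal structure is placed on $A$.

The velocity of the stretch is also represented by stretching only the inner half of each cylinder, at twice the rate. This Beltrami differential has modulus $1$ on a set of area $O(e^{-t}s)$ and vanishes elsewhere. The ray $t\ge0$ therefore has length $O(s)$, $O(\sqrt s)$ and $O(\Phi(s))$ in the three metrics. The same holds for the ray starting at $Y$.

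At time $t$ the two rays differ by a fixed Beltrami coefficient on $A$. Scaling this coefficient joins them by a path whose velocity is bounded independently of $t$ and is supported on area $O(e^{-t}s)$. The length of this path tends to $0$ as $t\to\infty$.
\end{proof}

\begin{prop}\label{prop:short}
There is a universal $\delta_0>0$ such that if $d_1(X,Y)<\delta\le\delta_0$, then $\dwp(X,Y)\lesssim\sqrt\delta$ and $\dl(X,Y)\lesssim\Phi(\delta)$.
\end{prop}

\begin{proof}
Take a path from $X$ to $Y$ of $d_1$-length less than $\delta$, with harmonic velocity $\mu_t$. Lift it to hyperbolic metrics $\rho_t$ on $S$ whose derivatives are trace-free and divergence-free \cite{Tr}. These metrics have a common area form, and lengths change at logarithmic rate at most $|\mu_t|$. Put $\sigma(x)=\int|\mu_t(x)|\,dt$. Then $\|\sigma\|_1<\delta$. At $x$, each $\rho_t$ is $e^{\sigma(x)}$-bi-Lipschitz to $\rho_0$, and the identity map $f\colon X\to Y$ has $|\mu_f|\le\sigma$.

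We use a subscript $t$ for quantities measured in $\rho_t$. Apply \eqref{eq:mean} at $x$ and along a shortest essential loop through $x$. For almost every $t$ this gives
\begin{equation}\label{eq:iota}
|\dot\iota_t(x)|+\iota_t(x)|\mu_t(x)|\lesssim\int_{B_t(x,2)}|\mu_t| .
\end{equation}
Let $I(x)$ be the integral of the right side over $t$. If $\iota_0(x)$ exceeds a large universal multiple of $I(x)$, then \eqref{eq:iota} shows first that $\iota_t(x)\ge\iota_0(x)/2$ for all $t$, and then that $\sigma(x)\le\frac1{10}$.

Always $I(x)<\delta$. So for small $\delta_0$ we have $\sigma\le\frac1{10}$ outside $\bigcup A_\gamma(e^{-10})$. For $x\in A_\gamma(e^{-10})$ it follows that $B_t(x,2)\subset A_\gamma(1)$. Hence $I(x)\le\delta_\gamma:=\int_{A_\gamma(1)}\sigma$. We conclude that $\sigma\le\frac1{10}$ outside $\bigcup A_\gamma(K\delta_\gamma)$, for a universal $K$.

Apply Lemma~\ref{lem:surgery} with $r_\gamma=e^{10}K\delta_\gamma$, so that $s\lesssim\delta$. If $x\notin A$, then $\sigma\le\frac1{10}$ on $B_0(x,10)$. Hence $B_t(x,2)\subset B_0(x,3)$ and $\iota_t(x)\asymp\iota_0(x)$. Now \eqref{eq:iota} gives, for every $y$,
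$$u^\#(y)\lesssim\frac1{\iota_0(y)}\int_{B_0(y,4)}\sigma .$$
By Fubini's theorem $\|u^\#\|_1\lesssim\delta$. Since $u^\#\le1$, we get $\|u^\#\|_2\lesssim\sqrt\delta$ and $\|u^\#\|_{\log}\lesssim\Phi(\delta)$.
\end{proof}

Subdividing a longer path into pieces of length $\delta_0/2$ gives the following.

\begin{cor}\label{cor:dist}
We have $\dwp\lesssim d_1+\sqrt{d_1}$ and $\dl\lesssim(1+d_1)\log g$.
\end{cor}

Together with \eqref{eq:norms}, this shows that $d_1$ and $\dwp$ have the same completion. That completion is the augmented Teichm\"uller space, obtained by adjoining the marked noded surfaces \cite{Mas,W2}.

\section{Bounding the core volume from below}\label{sec:lower}

In this section we prove the lower bounds in Theorems~\ref{thm:model} and~\ref{thm:wp}. The first step is a bound for $d_1$.

\begin{prop}\label{prop:d1}
For all $X$ and $Y$ we have $d_1(X,Y)\lesssim\vol(X,Y)$.
\end{prop}

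Fix $Y$ and put $W=V_R(\cdot,Y)$. By \eqref{eq:var}, $W$ is Lipschitz for $d_1$, so it extends to the completion. We need to know that opening nodes lowers $W$ at a definite rate.

\begin{lem}\label{lem:nodes}
Every noded surface $Z$ is the limit of a path $X_s\in\Teich(S)$ with
$$W(Z)-W(X_s)\ge(\kappa/2-o(1))\,d_1(Z,X_s)\qquad\text{as }s\to\infty.$$
\end{lem}

\begin{proof}
In this proof, error terms may depend on $Z$ and $Y$. Remove small horocyclic cusp neighborhoods from $Z$ to obtain $Z^\circ$. At each node insert a flat cylinder $C_s=\{0\le\im\zeta\le s\}/\Z$, using fixed boundary identifications. The resulting surfaces $X_s$ converge to $Z$.

Fix one cylinder, and let $\gamma$ be its core curve. Conjugate the holonomy of $\gamma$ in $Q(X_s,Y)$ so that $0$ is repelling and $\infty$ is attracting. On the strip covering $C_s$, the developing map is then $e^{\lambda G(\zeta)}$, where $\re\lambda>0$ and $G(\zeta+1)=G(\zeta)+1$. The map $G$ embeds $C_s$ in the flat torus
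$$E_s=\mathbb C/(\Z+\omega\Z),\qquad\omega=\omega(s)=2\pi i/\lambda .$$
By extremal length, $\im\omega\ge s$. In particular $\lambda\to0$.

\smallskip\noindent{\em Step 1: $\im\omega=s+O(1)$.}
It suffices to prove this along a subsequence of any sequence $s\to\infty$. Work in the normalized coordinate at a fixed point of the universal cover of $Y$. After passing to a subsequence, the Riemann maps of $\Omega_Y$ converge to a univalent map. Hence the holonomy representations converge to a faithful representation. In the limit $\gamma$ is parabolic, since $\lambda\to0$.

Enlarge $Z^\circ$ by a unit collar in each cylinder, and consider its two lifts adjacent to our strip. These domains do not depend on $s$. Their developing maps are univalent with values in $\{|\xi|\le2\}$, so we may assume that they converge. The limits are equivariant under nonabelian free groups, which cannot fix a point of the sphere. So the limits are nonconstant, and hence univalent. By equivariance they omit the parabolic fixed point of $\gamma$.

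The flat metric of $E_s$ is $|d\xi|/|v_s|$, where $v_s$ is the M\"obius vector field with multiplier $\lambda$ whose time-one map is $\gamma$. These fields converge to the generator of the parabolic, which vanishes only at its fixed point. Thus the two boundary curves of $G(C_s)$ have bounded length and lie a bounded distance apart in $E_s$. They are therefore contained in a horizontal band of bounded height.

The cylinder $G(C_s)$ has large modulus, so it does not lie in that band. It must then contain the complement of the band. Comparing moduli gives $s\ge\im\omega-O(1)$.

\smallskip\noindent{\em Step 2: $\lambda\sim2\pi/s$.}
For $s>s_0$, the stretch $X_{s_0}\to X_s$ induces an $(s/s_0)$-quasiconformal map of marked tori. So $\omega=\omega(s)$ is within hyperbolic distance $\log(s/s_0)$ of $\omega_0=\omega(s_0)$. This means that
$$(\re\omega-\re\omega_0)^2+(\im\omega)^2+(\im\omega_0)^2\le\im\omega\,\im\omega_0\Big(\frac s{s_0}+\frac{s_0}s\Big).$$
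Divide by $s^2$ and use Step 1 to get $\limsup(\re\omega)^2/s^2=O(1/s_0)$. Since $s_0$ is arbitrary, $\omega\sim is$.

\smallskip\noindent{\em Step 3: the derivative of $W$.}
By Koebe's theorem, $G''/G'$ is bounded on $1\le\im\zeta\le s-1$. It is periodic. Its mean is zero, because an essential simple loop in a flat cylinder has turning number zero. Its Fourier expansion shows that it is $O(e^{-\pi s})$ within bounded distance of the middle circle. The mean of $G'$ is $1$, so $G'=1+O(e^{-\pi s})$ there.

The same applies to the Fuchsian developing map $e^{\ell G_0(\zeta)}$, where $\ell=\ell_\gamma(X_s)\le\pi/s$. Subtracting the two Schwarzians, we find on the central subcylinder of height $1$ that
$$\phi_{X_s}=\Big(\frac{\ell^2-\lambda^2}2+O(e^{-\pi s})\Big)d\zeta^2 .$$

The velocity of $X_s$ is represented by $-\frac12\,d\bar\zeta/d\zeta$ on these central subcylinders. By the Schwarz lemma, each has hyperbolic area at most $(1+o(1))\pi^2/s^2$. If $Z$ has $k$ nodes, we obtain
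$$\frac{d}{ds}W(X_s)\ge\Big(\frac34-o(1)\Big)\frac{\kappa k\pi^2}{s^2},\qquad
\|\dot X_s\|_1\le\Big(\frac32+o(1)\Big)\frac{k\pi^2}{s^2}.$$
Integrating from $s$ to $\infty$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:d1}]
The function $W$ is continuous and nonnegative on a complete metric space. Let $\epsilon=\kappa/60$. Ekeland's principle \cite{Ek} gives a point $Z$ of the completion with
$$W(Z)+\epsilon\,d_1(X,Z)\le W(X),\qquad W(Z')\ge W(Z)-\epsilon\,d_1(Z,Z')\ \text{ for all }Z'.$$
The first inequality gives $d_1(X,Z)\lesssim\vol(X,Y)$. By the second and Lemma~\ref{lem:nodes}, $Z$ has no nodes. By the second and \eqref{eq:var}, $\|\phi_Z[Y]\|_\infty\le3\epsilon/\kappa=\frac1{20}$.

The reflection $Z\to Y$ thus has Beltrami coefficient of modulus at most $\frac1{10}$. Lemma~\ref{lem:bers} gives $\|\phi_Y[Z]\|_\infty\le\frac32\tanh^{-1}\frac1{10}<\frac14$. So we may apply Lemma~\ref{lem:surgery}, with $A=\varnothing$, to the reflection $Y\to Z$. Using Lemmas~\ref{lem:bers} and~\ref{lem:L1}, we find
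\[
d_1(Y,Z)\lesssim\|\phi_Y[Z]\|_1\le\|\phi_Y[X]\|_1+\tfrac32\,d_1(X,Z)\lesssim\vol(X,Y).\qedhere
\]
\end{proof}

\head{The roundness of the limit set.}
For $x\in\Omega_X$, let $\theta(x)$ be the least $t\in[0,1]$ such that
$$\{|\xi|<1-t\}\subset\Omega_Y\subset\{|\xi|<1+t\}$$
in the normalized coordinate at $x$. This defines a continuous function on $X$.

\begin{lem}\label{lem:theta}
The function $\theta$ has the following properties.
\begin{enumerate}
\item If $\theta(x)\le\frac12$, then $\big|\log|zF(z)|\big|\lesssim\theta(x)$ on $\D$. Everywhere $|\phi_X|\lesssim\theta$.
\item $\theta(x')\lesssim e^{d(x,x')}\theta(x)$ for all $x,x'$.
\item $\|\theta\|_1\lesssim\vol(X,Y)+\dwp(X,Y)^2$.
\item For a universal $\theta_0>0$, the reflection $R$ embeds $\{\theta\le\theta_0\}\subset\Omega_X$ in $\Omega_Y$, and $|\phi_X|\le\frac14$ on this set.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply the maximum principle to the real part of $\log(zF(z))=b_1z^2+\cdots$. This also gives $|b_1|\lesssim\theta(x)$ when $\theta(x)\le\frac12$. Otherwise use $|b_1|\le1$.

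We record a variant. Suppose $\Omega_Y$ lies between the disks of radii $\varrho(1\pm t)$ about some center $c$, with $t\le\frac12$. Then $\log(z(F-c)/\varrho)$ has real part $O(t)$. Its first two Taylor coefficients give $\varrho=1+O(t)$ and $c=O(t)$. So $\theta(x)\lesssim t$. The hypothesis is invariant under affine maps, so it may be checked in any M\"obius coordinate with $x=\infty$.

(2) Let $d=d(x,x')$. We may assume that $e^d\theta(x)$ is small. In the normalized coordinate at $x$, the round disk $\{|\xi|>1-\theta(x)\}$ contains $\Omega_X$. So $x'$ is within distance $d$ of $\infty$ in the hyperbolic metric of that disk. An automorphism of the disk taking $x'$ to $\infty$ has derivative $O(e^d)$ on the annulus $\big||\xi|-1\big|\le\theta(x)$. Now apply the variant at $x'$.

(3) Let $o(x)\in\mathbb H^3$ be the point at height $1$ over $\xi=0$. Its visual metric agrees at $x$ with the hyperbolic metric of $\Omega_X$. Let $v(x)$ be the volume of the part of the convex hull of $\Lambda$ within distance $R_0$ of $o(x)$, where $R_0$ is a large universal constant.

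Fix $q\in\mathbb H^3$. On the set $\{x:d(o(x),q)\le R_0\}$, the hyperbolic metric is at most $e^{R_0}$ times the visual metric from $q$. So this set has bounded area. Fubini's theorem gives $\|v\|_1\lesssim\vol(X,Y)$. By Lemma~\ref{lem:bers}, it now suffices to show that $\theta\lesssim v+\beta_X^2$. We may assume that $v=v(x)$ is small.

Choose three points of $\Lambda$ at mutual Euclidean distance at least $\frac12$, and let $\Gamma$ be the circle through them. Their ideal triangle contains a disk of fixed radius at bounded distance from $o(x)$. If a point of $\Lambda$ is at spherical distance $t$ from $\Gamma$, the cone from this disk to that point contributes volume $\gtrsim t$ to $v$. Hence $\Lambda$ lies in a round band of width $O(v)$ about $\Gamma$.

Each of the two complementary caps lies in $\Omega_X$ or in $\Omega_Y$. They cannot both lie in $\Omega_Y$, since $\Omega_X\supset\{|\xi|>2\}$. If both lie in $\Omega_X$, then $\area_\xi(\Omega_Y)\lesssim v$ and $\beta_X(x)^2\ge\frac12$. Otherwise $\Lambda$ separates the caps, so all of $\Gamma$ is within $O(v)$ of $\Lambda$. Then $\Gamma$ is a Euclidean circle of radius $\asymp1$ in $\{|\xi|\le3\}$, and the variant gives $\theta(x)\lesssim v$.

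(4) If $\theta(x)<1$, then $R(x)\in\Omega_Y$. In view of (1), only injectivity needs proof. Suppose that $R(x)=R(x')$ with $\theta(x),\theta(x')\le\theta_0$. The two normalized coordinates are related by a M\"obius map fixing $0$. This map and its inverse both send the disk of radius $1-\theta_0$ into the disk of radius $1+\theta_0$. For small $\theta_0$ the map is therefore close to a rotation. So $|\xi(x')|$ is large, and by (1) we have $x'=F(z)$ with $|z|\le\frac12$.

Again by (1), $R\circ F$ is $C^1$-close to $\bar z$ on $\{|z|\le\frac12\}$. It is thus injective there, and $x'=x$.
\end{proof}

\begin{prop}\label{prop:small}
There is a universal $v_0>0$ such that if $0<V=\vol(X,Y)\le v_0$, then
$$\dwp(X,Y)^2\lesssim\frac V{\log(1/V)},\qquad\dl(X,Y)\lesssim V\log g .$$
\end{prop}

\begin{proof}
Proposition~\ref{prop:d1} and Corollary~\ref{cor:dist} give $\dwp(X,Y)^2\lesssim V$. By Lemma~\ref{lem:theta}(3) and (2),
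\begin{equation}\label{eq:thick}
\|\theta\|_1\lesssim V,\qquad\theta\lesssim V/\iota .
\end{equation}
Below, $\gamma$ ranges over the simple closed geodesics of $X$ of length at most $\frac14$. Put $V_\gamma=\int_{A_\gamma(1)}\theta$, so that $\sum V_\gamma\lesssim V$.

Let $x\in A_\gamma(\frac12)$ lie on a circle of length $r$. For $0\le s\le\log(1/r)$, the circle at distance $s$ farther out has length between $re^s/2$ and $1$. On that circle $\theta\gtrsim e^{-s}\theta(x)$. Integrating in $s$ gives
\begin{equation}\label{eq:collar}
\theta(x)\,r\log(1/r)\lesssim V_\gamma .
\end{equation}

\smallskip\noindent{\em Constructing a map.}
Put $r_\gamma=KV_\gamma/\log(1/V)$ and $A=\bigcup A_\gamma(r_\gamma)$. Let $X'$ be the closure of $X-A$. On $X'\cap A_\gamma(\sqrt V)$ we have $\theta\lesssim1/K$ by \eqref{eq:collar}. Outside $\bigcup A_\gamma(\sqrt V)$ we have $\theta\lesssim\sqrt V$ by \eqref{eq:thick}. Fix $K$ large and then $v_0$ small, so that $\theta\le\theta_0$ on $X'$ and all $r_\gamma\le1$.

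By Lemma~\ref{lem:theta}(4), $R$ descends to an embedding $X'\to Y$. By equivariance it is homotopic to the restriction of the marking. The images of the two boundary curves of a component of $A$ are disjoint and homotopic, so they bound an annulus in $Y$. The interior of this annulus misses the image of $X'$, whose components are incompressible with nonabelian fundamental group.

The embedding therefore extends to a diffeomorphism $f\colon X\to Y$. Up to isotopy, $f$ differs from the marking by Dehn twists in $A$, and we choose the extension so as to cancel them. Lemma~\ref{lem:surgery} and \eqref{eq:mean} give
\begin{equation}\label{eq:two}
\dwp(X,Y)^2\lesssim\|\phi_X\|_2^2+s,\qquad\dl(X,Y)\lesssim\|\phi_X\|_{\log}+\Phi(s),
\end{equation}
where $s=\sum r_\gamma\lesssim V/\log(1/V)$. In particular $\Phi(s)\lesssim V\log g$.

\smallskip\noindent{\em Estimating the Schwarzian.}
Outside the interiors of the annuli $A_\gamma(\frac12)$, we have $|\phi_X|\lesssim V$ by \eqref{eq:thick}. In such an annulus, use the flat coordinate $\zeta\in\mathbb C/\Z$, in which the metric is $r^2|d\zeta|^2$. The flat distance to the boundary is at least $1/r-2$. A Fourier expansion therefore gives $\phi_X=(c+O(Ve^{-2\pi/r}))\,d\zeta^2$ for a constant $c$.

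Let $\theta_\gamma$ be the value of $\theta$ at a point of $\gamma$. Evaluating there gives $|c|/\ell_\gamma^2\lesssim\theta_\gamma+V$. Hence
$$|\phi_X|\lesssim h+\sum_\gamma\theta_\gamma\,(\ell_\gamma/r)^2\,1_{A_\gamma(1/2)},\qquad h=\min(|\phi_X|,V).$$
Since $\|h\|_1\lesssim V$, we have $\|h\|_2\lesssim V$ and $\|h\|_{\log}\lesssim V\log g$.

The function $(\ell_\gamma/r)^2$ exceeds $t$ on area at most $2\ell_\gamma/\sqrt t$. So its squared $L^2$ norm is $O(\ell_\gamma)$, and its $L\log L$ norm is $O(\Phi(\ell_\gamma))$. We have $\Phi(\ell_\gamma)\lesssim\ell_\gamma\log(1/\ell_\gamma)\log g$, so \eqref{eq:collar} yields
$$\|\phi_X\|_{\log}\lesssim V\log g,\qquad
\|\phi_X\|_2^2\lesssim V^2+\sum_\gamma\frac{\theta_\gamma V_\gamma}{\log(1/\ell_\gamma)} .$$
For each $\gamma$, either $\ell_\gamma\le\sqrt V$ or $\theta_\gamma\lesssim\sqrt V$. In both cases $\theta_\gamma/\log(1/\ell_\gamma)\lesssim1/\log(1/V)$. Substituting in \eqref{eq:two} completes the proof.
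\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:model} and~\ref{thm:wp}]
Let $V=\vol(X,Y)$ and $d=\dwp(X,Y)>0$. Then $V>0$ by Proposition~\ref{prop:d1}. Note that $d^2\log(1+1/d)\le d$.

If $V\ge v_0$, Proposition~\ref{prop:d1} and Corollary~\ref{cor:dist} give $d\lesssim V$ and $\dl\lesssim V\log g$, as required. If $V\le v_0$, Proposition~\ref{prop:small} gives the bound on $\dl$. The Weil-Petersson bound is then trivial if $d\le V$. If $d>V$, the same proposition gives $d^2\log(1+1/d)\lesssim d^2\log(1/V)\lesssim V$.
\end{proof}

\section{Bounding the core volume from above}\label{sec:upper}

For a function $u$ on a hyperbolic surface, define the maximal function
$$Mu(x)=\sum_{k\ge1}e^{-k}\sup_{B(x,k)}|u| .$$

\begin{lem}\label{lem:max}
We have $\|Mu\|_1\lesssim\|u^\#\|_{\log}$.
\end{lem}

\begin{proof}
Let $m=\area\{u^\#>t\}$. By Lemma~\ref{lem:area}, the set where $\sup_{B(x,k)}|u|>t$ has area $\lesssim\min(\fa,e^km)$. Also $\sum_ke^{-k}\min(\fa,e^km)\lesssim\Phi(m)$. Now integrate in $t$.
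\end{proof}

\begin{lem}\label{lem:proj}
We have $p_X\lesssim M|\phi_X|$.
\end{lem}

\begin{proof}
Let $m=M|\phi_X|(x)$. Since $p_X\le1$, we may assume that $m$ is small. Choose a M\"obius coordinate in which the Riemann map at $x$ is $f(z)=z+O(z^3)$. Let $Sf$ be its Schwarzian, and let $q(s)$ be the maximum of the Euclidean modulus of $Sf$ on $\{|z|\le s\}$. This disk has hyperbolic radius at most $\log(2/(1-s))$. So
\begin{equation}\label{eq:q}
q(s)\le\frac{Cm}{(1-s)^3},\qquad\int_0^1q(s)(1-s)^2\,ds\le Cm
\end{equation}
for a universal $C$.

The function $N=f''/f'$ satisfies $N'=Sf+N^2/2$ and $N(0)=0$. Fix a universal $K\ge C$ and work in the disk $|z|=s\le1-Km$. As long as $|N|\le Cm/(1-s)^2$ along a radius, integration gives
$$|N|\le\frac{Cm}{2(1-s)^2}+\frac{C^2m^2}{6(1-s)^3}\le\frac23\cdot\frac{Cm}{(1-s)^2}.$$
By continuity this bound holds throughout the disk, and $f$ has no pole there. Integrating along radii, we get
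$$N=\int_0^zSf+O\Big(\frac{m^2}{(1-s)^3}\Big),\qquad
f'=\exp\int_0^zN=1+\int_0^zN+O\Big(\frac{m^2}{(1-s)^2}\Big).$$
One more integration, with \eqref{eq:q}, gives
$$|f(z)-z|\lesssim\int_0^sq(t)(s-t)^2\,dt+\frac{m^2}{1-s}\lesssim m .$$
So $\Omega_X$ contains a round disk of radius $1-O(m)$ about $0$, and $p_X(x)\lesssim m$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:model} and~\ref{thm:wp}]
By \eqref{eq:split} and Lemma~\ref{lem:proj},
\begin{equation}\label{eq:upper}
\vol(X,Y)\lesssim d_1(X,Y)+\big\|M|\phi_X|\big\|_1+\big\|M|\phi_Y|\big\|_1 .
\end{equation}
By Lemma~\ref{lem:max}, \eqref{eq:mean} and Lemma~\ref{lem:bers}, the last two terms are $O(\dl(X,Y))$. Finally $d_1\le\dl\le\sqrt{2\fa}\,\dwp$ by \eqref{eq:norms}.
\end{proof}

\head{Remark.}
Since $|\phi_X|\le\frac32$, we can also estimate $\|\phi_X\|_{\log}$ by the last inequality of \eqref{eq:norms}. With Proposition~\ref{prop:d1}, this gives
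$$d_1\lesssim\vol\lesssim d_1\log(2+g/d_1).$$

\section{Extremal examples}\label{sec:sharp}

We now complete the proofs of Theorems~\ref{thm:model} and~\ref{thm:wp} by showing that all four inequalities are attained.

\head{The upper bounds.}
Fix a surface $X$ of genus $2$. Then $\dwp(X,Y)\lesssim d_1(X,Y)$ for all $Y$. This holds near $X$ because both metrics are Finsler, and elsewhere by Corollary~\ref{cor:dist}. So $\vol(X,Y)\gtrsim\dwp(X,Y)\gtrsim\dl(X,Y)$.

Pass to a cover of degree $g-1$. The volume is multiplied by $g-1$. The distance $\dl$ is multiplied by at most $g-1$, and $\dwp$ by at most $\sqrt{g-1}$. So the lifted pairs satisfy $\vol\gtrsim\dl$ and $\vol\gtrsim\sqrt g\,\dwp$. Their volumes are unbounded as $Y$ varies. By continuity, their Weil-Petersson distances take every positive value.

\head{The lower bounds.}
Take the pants decomposition of $S$ whose dual graph is a chain of alternating single and double edges, with a loop at each end. Build $X$ with zero twists and all cuffs of length $1$, except that one terminal loop $\gamma$ has length $\ell\le\frac14$. Then
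$$\iota\gtrsim\ell,\qquad\area B(x,k)\lesssim k\quad(k\ge1).$$
These estimates also hold on any surface that is $2\pi$-quasiconformal to $X$, since cuff lengths change by at most that factor.

On such a surface, Lemma~\ref{lem:area} and \eqref{eq:mean} show that the function $x\mapsto\sup_{B(x,k)}|\phi|$ has integral $\lesssim\min(e^k,k/\ell)\|\phi\|_1$. Sum over $k$, and use \eqref{eq:upper} and Lemma~\ref{lem:bers}. For two such surfaces, with arbitrary markings, we obtain
\begin{equation}\label{eq:chain}
\vol(X,Y)\lesssim\log(1/\ell)\,d_1(X,Y).
\end{equation}

For small distances, obtain $Y$ by stretching the cylinder $A_\gamma(2\ell)$ by the factor $2\pi$. Its modulus was at least $1/\ell$, so $\ell_\gamma(Y)\le\ell/2$. By Lemma~\ref{lem:area}, $d_1(X,Y)\lesssim\ell$ and $\dwp(X,Y)\lesssim\sqrt\ell$.

Consider any path with harmonic velocity $\mu$. While $\ell_\gamma\le\frac14$, we have $|\dot\ell_\gamma|\lesssim\int_{\cN_2(\gamma)}|\mu|$, as in \eqref{eq:iota}. The set $\cN_2(\gamma)$ has area $O(\ell_\gamma)$. Hence
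$$|\dot\ell_\gamma|\lesssim\sqrt{\ell_\gamma}\,\|\mu\|_2,\qquad|\dot\ell_\gamma|\lesssim\|\mu\|_{\log}/\log g .$$
The first inequality shows that $d=\dwp(X,Y)\asymp\sqrt\ell$. Then \eqref{eq:chain} gives $\vol(X,Y)\lesssim d^2\log(1+1/d)$. For $\ell=\frac14$, the second inequality gives $\dl(X,Y)\gtrsim\log g$, while $\vol(X,Y)\lesssim1$.

For large distances, take $\ell=\frac14$. Let $\psi$ be a fixed diffeomorphism in a pseudo-Anosov class of the one-holed torus at the other end of the chain, extended by the identity. By Lemma~\ref{lem:area}, both $d_1(X,\psi X)$ and $\dwp(X,\psi X)$ are universally bounded. So $\dwp(X,\psi^nX)\lesssim n$, and \eqref{eq:chain} gives $\vol(X,\psi^nX)\lesssim n$.

The stratum where the boundary of this torus is pinched is a convex metric product in the Weil-Petersson completion. So the stable translation length of $\psi$ equals its translation length on the Teichm\"uller space of the punctured torus. That length is positive and independent of $g$; see \cite{DW,W2} for these facts. Hence $\dwp(X,\psi^nX)\asymp n$, and the lower bound is attained at large scales too.

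\section{The dependence on the genus}\label{sec:genus}

\begin{proof}[Proof of Theorem~\ref{thm:no}]
Suppose that metrics with $D\le\vol\le C_0D$ exist for arbitrarily large $g$. Let $X_t$, $0\le t\le1$, be a smooth path in such a genus, with harmonic velocity $\mu_t$. For any partition of $[0,1]$ we have $\vol(X_0,X_1)\le C_0\sum\vol(X_{t_i},X_{t_{i+1}})$.

On the Fuchsian locus, the formula for $\dot b_1$ in Lemma~\ref{lem:bers} gives $|\phi_{X_t}[X_{t+\epsilon}]|=\frac12|\epsilon\mu_t|+o(\epsilon)$, uniformly along the path. Refining the partition and using \eqref{eq:upper}, we get
\begin{equation}\label{eq:path}
\vol(X_0,X_1)\lesssim C_0\int_0^1\big\|M|\mu_t|\big\|_1\,dt .
\end{equation}
We construct a path that violates this. It depends on a number $J$, a function $\chi$ and integers $n,j,k$, chosen in that order.

\smallskip\noindent{\em Step 1: a motion of the circle.}
For $a\in[1,2]$, put $c=2\pi+a$ and $b=\sqrt{c^2-4\pi^2}$. Let $\Psi_{t,a}$ be the flow of $\dot y=b\sin(y-ct)$ from time $0$ to time $t$. The variable $y-ct$ decreases by $2\pi$ in time $2\pi/\sqrt{c^2-b^2}=1$. So $\Psi_{1,a}(y)=y+a$.

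Let $\chi\colon\R/2\pi\Z\to[1,2]$ be smooth. For large $n$,
$$h_t(x)=\frac1n\Psi_{t,\chi(x)}(nx)$$
is an isotopy of $\R/2\pi\Z$ from the identity to $x+\chi(x)/n$. Its velocity field is $v_t(y)=n^{-1}b\sin(ny-ct)$, with $a=\chi(h_t^{-1}y)$. Since $h_t^{-1}y=y+O(1/n)$, for large $n$ we have
\begin{equation}\label{eq:v}
|v_t|\lesssim n^{-1},\quad|v_t'|\lesssim1,\quad v_t=w_t'+O_\chi(n^{-2}),\quad|w_t|\lesssim n^{-2}.
\end{equation}
Here $w_t(y)=-n^{-2}b\cos(ny-ct)$, with $a=\chi(y)$.

\smallskip\noindent{\em Step 2: a deformation of an annulus.}
Let $\Sigma=\{0<\im\zeta<\pi\}/2\pi\Z$. Its core geodesic has length $2\pi$ and passes through $x_0=i\pi/2$. Extend $h_t$ to a smooth isotopy $f_t$ of the closed annulus that is the identity for $\im\zeta\ge1$ and satisfies
$$f_t(x+is)=h_t(x)+is\,h_t'(x)-\tfrac12s^2h_t''(x)\qquad\text{for small }s .$$
Its Beltrami coefficient $\nu_t$ then satisfies $|\dot\nu_t|=O_{\chi,n}(s^2)$, where $s=\im\zeta$.

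Identify the deformed annulus with $\Sigma$ by $f_t$. The harmonic velocity $\mu_t^\Sigma$ depends only on the boundary field $v_t$. In the upper half-plane it is given by the third derivative of the Cauchy integral of that field. In the coordinate $\zeta$ this becomes
$$|\mu_t^\Sigma(\zeta)|={\rm const}\cdot\sin^2s\;\Big|\int_\R\frac{v_t(x)\,dx}{\sinh^4((x-\zeta)/2)}\Big| .$$
For $s\ge\pi/2$ this is $O(n^{-1}\sin^2s)$.

For $s\le\pi/2$ we use \eqref{eq:v} in two ways. We may subtract $v_t(\re\zeta)$ from $v_t$, noting that the integral of the kernel is a constant. Or we may integrate $w_t'$ by parts. The result is
$$|\mu_t^\Sigma|\lesssim\min\big(1,\ (ns)^{-2}+O_\chi(n^{-2})/s\big).$$
The distance from $\zeta$ to $x_0$ is $\log(1/s)+O(1)$. So for large $n$,
\begin{equation}\label{eq:cheap}
M|\mu_t^\Sigma|(x_0)+\int_{s\ge\pi/2}|\mu_t^\Sigma|\lesssim\frac1n ,
\end{equation}
with a constant that does not depend on $\chi$.

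\smallskip\noindent{\em Step 3: the drift.}
Lift $\nu_1$ to the disk centered at $x_0$, extend it by zero, and solve the Beltrami equation. Let $F$ be the normalized Riemann map of the undeformed side. It depends only on the boundary values of $f_1$. To compute it we may therefore replace $f_1$ by $\zeta+n^{-1}\chi(\re\zeta)\eta(\im\zeta)$, where $\eta$ is a fixed cutoff function.

Let $\tilde\chi(\vartheta)\partial_\vartheta$ be the field on the unit circle that corresponds to $\chi$ on the lower boundary of the strip and to $0$ on the upper one. Then $|\tilde\chi|\le2$. The formula for $\dot F$ in Lemma~\ref{lem:bers} and Stokes' theorem give, locally uniformly in $z$,
$$\log(zF(z))=\frac{H(z)}n+O_\chi(n^{-2}),\qquad
H(z)=\frac i{2\pi}\sum_{m\ge2}z^m\int_0^{2\pi}\tilde\chi\,e^{im\vartheta}\,d\vartheta .$$
Up to sign, reflection and a bounded error, $2\re H$ is the conjugate Poisson integral of $\tilde\chi$. This is unbounded for a function with a jump. We take $\chi$ to be a smooth function close to a nonconstant step function, so that $|\re H(z_0)|>2J$ at some point $z_0\in\D$. For large $n$ we then have
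\begin{equation}\label{eq:drift}
\big|\log|z_0F(z_0)|\big|>J/n .
\end{equation}
Now fix $\chi$ and $n\ge J$.

\smallskip\noindent{\em Step 4: closed surfaces.}
Truncate a hyperbolic funnel with boundary length $2\pi$ by a regular polygon with $4k$ sides and angles $2\pi/4k$. The sides lie at the distance $w$ from the boundary given by $\sinh w\,\sinh(\pi/4k)=\cos(\pi/4k)$. Glue them in the standard pattern. This gives a surface $T_k$ of genus $k$ whose geodesic boundary has an embedded collar of width $\log k-O(1)$.

Let $X_0=T_j\cup_\gamma T_k$, of genus $g=j+k$. Identify its annular cover along $\gamma$ with $\Sigma$, with $T_j$ on the lower side. Define $X_t$ by the Beltrami coefficient that equals $\nu_t$ on the collar in $T_j$ and vanishes elsewhere. Let $\mu_t$ be its harmonic velocity. Let $U_t\subset X_t$ be the side of the geodesic $\gamma$ of genus $k$, and write $x_0$ for a base point on that geodesic.

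As $j,k\to\infty$, the lifted coefficients and their $t$-derivatives converge boundedly and pointwise to $\nu_t$ and $\dot\nu_t$. So the normalized solutions of the Beltrami equation and their $t$-derivatives converge locally uniformly \cite{AB}. Thus $(X_t,x_0)$ converges geometrically to $(\Sigma,x_0)$, and $\mu_t\to\mu_t^\Sigma$ boundedly and locally uniformly.

No $L^1$ mass is lost in this limit. Indeed, by Lemma~\ref{lem:area} and the decay of $\dot\nu_t$, the part of the deformation at distance greater than $R_1$ from $\gamma$ contributes $O_{\chi,n}(e^{-R_1})$ to $\|\mu_t\|_1$. The contribution of the remaining part is dominated by $\cA$ applied to a bounded function supported within bounded distance of $x_0$. Its tails are therefore uniformly small. Put
$$e_t=M|\mu_t|(x_0)+\int_{U_t}|\mu_t| .$$
By \eqref{eq:cheap} and dominated convergence, $\int_0^1e_t\,dt\lesssim1/n$ for all large $j$ and $k$. Likewise, \eqref{eq:drift} holds for the Riemann map of $\Omega_{X_0}$ in $Q(X_0,X_1)$. By Lemma~\ref{lem:theta}(1), $\theta(x_0)\gtrsim J/n$. Fix such a $j$.

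\smallskip\noindent{\em Step 5: comparison.}
From now on, $O(1)$ denotes a bound independent of $k$. Split $|\mu_t|=u_1+u_2$, where $u_1=|\mu_t|1_{U_t}$.

By \eqref{eq:mean}, $\|u_1^\#\|_1\lesssim e_t$, and $u_1^\#$ is $O(1)$. Lemma~\ref{lem:max} and \eqref{eq:norms} give $\|Mu_1\|_1\lesssim e_t\log g+O(1)$.

The function $Mu_2$ has integral $O(1)$ over the side of genus $j$. On $U_t$ it satisfies $Mu_2(x)\lesssim e^{-d(x,\gamma)}e_t$. By Lemma~\ref{lem:area}, the integral of $e^{-d(x,\gamma)}$ is $\lesssim\log g$. So \eqref{eq:path} gives
$$\vol(X_0,X_1)\lesssim\frac{C_0}n\log g+O(1).$$

On the other hand, integrating Lemma~\ref{lem:theta}(2) over the collar in $T_k$ gives $\|\theta\|_1\gtrsim(J/n)\log k$. By Lemma~\ref{lem:area}, $\dwp(X_0,X_1)=O(1)$. So Lemma~\ref{lem:theta}(3) gives
$$\frac Jn\log k\lesssim\vol(X_0,X_1)+O(1).$$
Let $k\to\infty$ through values for which a metric $D$ exists in genus $j+k$. We obtain $J\lesssim C_0$. This is a contradiction, since $J$ was arbitrary.
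\end{proof}

\begin{thebibliography}{BBB2}

\bibitem[AB]{AB} L. Ahlfors and L. Bers. Riemann's mapping theorem for variable metrics. {\em Ann. of Math.} {\bf72} (1960), 385--404.

\bibitem[AW]{AW} L. Ahlfors and G. Weill. A uniqueness theorem for Beltrami equations. {\em Proc. Amer. Math. Soc.} {\bf13} (1962), 975--978.

\bibitem[ATW]{ATW} T. Aougab, S. Taylor and R. Webb. Effective Masur-Minsky distance formulas and applications to hyperbolic 3-manifolds. Preprint.

\bibitem[BF]{BF} T. Barbot and F. Fillastre. Quasi-Fuchsian co-Minkowski manifolds. arXiv:1801.10429.

\bibitem[BS]{BS} C. Bennett and R. Sharpley. {\em Interpolation of Operators}. Academic Press, 1988.

\bibitem[Bi]{Bi} C. Bishop. Weil-Petersson curves, $\beta$-numbers, and minimal surfaces. {\em Ann. of Math.} {\bf202} (2025).

\bibitem[BBB1]{BBB1} M. Bridgeman, J. Brock and K. Bromberg. Schwarzian derivatives, projective structures, and the Weil-Petersson gradient flow for renormalized volume. {\em Duke Math. J.} {\bf168} (2019), 867--896. arXiv:1704.06021.

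\bibitem[BBB2]{BBB2} M. Bridgeman, J. Brock and K. Bromberg. The Weil-Petersson gradient flow of renormalized volume and 3-dimensional convex cores. {\em Geom. Topol.} {\bf27} (2023). arXiv:2003.00337.

\bibitem[BB]{BB} M. Bridgeman and K. Bromberg. Epstein surfaces, $W$-volume, and the Osgood-Stowe differential. arXiv:2402.15065.

\bibitem[Br]{Br} J. Brock. The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores. {\em J. Amer. Math. Soc.} {\bf16} (2003), 495--535.

\bibitem[Bu]{Bu} P. Buser. {\em Geometry and Spectra of Compact Riemann Surfaces}. Birkh\"auser, 1992.

\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth. Classification of Weil-Petersson isometries. {\em Amer. J. Math.} {\bf125} (2003), 941--975.

\bibitem[Ek]{Ek} I. Ekeland. On the variational principle. {\em J. Math. Anal. Appl.} {\bf47} (1974), 324--353.

\bibitem[KS]{KS} K. Krasnov and J.-M. Schlenker. On the renormalized volume of hyperbolic 3-manifolds. {\em Comm. Math. Phys.} {\bf279} (2008), 637--668.

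\bibitem[Ma]{Ma} H. Masai. Compactification and distance on Teichm\"uller space via renormalized volume. arXiv:2108.06059.

\bibitem[Mas]{Mas} H. Masur. The extension of the Weil-Petersson metric to the boundary of Teichm\"uller space. {\em Duke Math. J.} {\bf43} (1976), 623--635.

\bibitem[Ru]{Ru} C. G. Rudd. Scalar curvature, volume, and Weil-Petersson translation length. arXiv:2610.21885.

\bibitem[Sch]{Sch} J.-M. Schlenker. The renormalized volume and the volume of the convex core of quasifuchsian manifolds. {\em Math. Res. Lett.} {\bf20} (2013), 773--786.

\bibitem[TT1]{TT1} L. Takhtajan and L.-P. Teo. Liouville action and Weil-Petersson metric on deformation spaces, global Kleinian reciprocity and holography. {\em Comm. Math. Phys.} {\bf239} (2003), 183--240.

\bibitem[TT2]{TT2} L. Takhtajan and L.-P. Teo. Weil-Petersson metric on the universal Teichm\"uller space. {\em Mem. Amer. Math. Soc.} {\bf183} (2006), no.~861.

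\bibitem[Tr]{Tr} A. Tromba. {\em Teichm\"uller Theory in Riemannian Geometry}. Birkh\"auser, 1992.

\bibitem[W1]{W1} S. Wolpert. Noncompleteness of the Weil-Petersson metric for Teichm\"uller space. {\em Pacific J. Math.} {\bf61} (1975), 573--577.

\bibitem[W2]{W2} S. Wolpert. Geometry of the Weil-Petersson completion of Teichm\"uller space. In {\em Surveys in Differential Geometry VIII}, 357--393. International Press, 2003.

\end{thebibliography}

\end{document}
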